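\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tits}{\mathbf T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\bs}{\backslash}

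\begin{document}

\title[Skeleta of modular curves and Shimura varieties]{Skeleta of modular curves and Harris--Taylor Shimura varieties at all primes and levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\geq5$, Helminck described the pruned Berkovich skeleton of every modular curve in terms of double cosets over a metric tree. We extend this description to all primes and to all dimensions. At $p=2,3$ we obtain the pruned skeleton with its edge lengths, and hence the toric rank and the monodromy pairing, for every congruence subgroup. For a Harris--Taylor Shimura variety with arbitrary level at the distinguished place, we construct a deformation retraction of the Berkovich space onto an explicit polyhedral complex. Each geometric component is homotopy equivalent to the join of its supersingular points at maximal level with a quotient of the Tits building. Locally, the geometric components of the Lubin--Tate and Drinfeld towers are contractible at every level and in every dimension. The proofs use neither semistable models nor the local Langlands correspondence.
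\end{abstract}

\maketitle

\section{Introduction}

Let $H\subset\PSL_2(\hat\Z)$ be an open subgroup and let $\phi_H:X_H\to X(1)$ be the associated modular curve over $\C_p$. The semistable toric rank and the monodromy pairing of its Jacobian depend only on the \emph{pruned skeleton} of $X_H^{\an}$. This is the metric graph left over from the minimal skeleton once all trees attached at a single point are contracted. The main theorem of \cite{Hel} computes it for $p\geq5$. The proof there uses Weinstein's semistable models \cite{Wei} and the tameness of the prime-to-$p$ part of the tower. In this paper we remove the condition on $p$, and then the restriction to curves.

We first describe the answer for modular curves. Put $\hat\Z'=\prod_{\ell\neq p}\Z_\ell$. For a supersingular elliptic curve $E_j/\overline\F_p$ with invariant $j$, let $A_j\subset\SL_2(\hat\Z')$ be $\mathrm{Aut}(E_j)$, written in a symplectic basis of the prime-to-$p$ Tate module, and put $b_j=|A_j|/2$. Choose a lift of $E_j$ to $W(\overline\F_p)$. Let $e_j\subset X(1)^{\an}$ be the segment of length $b_jp/(p+1)$ from the Gauss point in the direction of this lift, and let $\cT_\can=\bigcup_je_j$. For $p=2$ this is one segment of length $8$ pointing to $j=0$, and $|A_j|=24$. For $p=3$ it is one segment of length $9/2$ pointing to $j=1728$, and $|A_j|=12$.

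Let $I_n\subset\SL_2(\Z_p)$ be the group of matrices that are upper triangular modulo $p^n$, and let $B=\bigcap I_n$. We label the point of $e_j$ at distance $b_jr$ from the Gauss point by the image in $\PSL_2(\hat\Z)$ of
\begin{equation}\label{eq:table}
\begin{cases}
B\times\SL_2(\hat\Z')&\text{if }r=0,\\
I_n\times A_j&\text{if }p^{1-n}/(p+1)\leq r<p^{2-n}/(p+1),\ n\geq1,\\
\SL_2(\Z_p)\times A_j&\text{if }r=p/(p+1).
\end{cases}
\end{equation}
Gluing the double coset spaces of these groups gives a metric graph $\cT_{\can,H}$, see Section~\ref{sec:labelings}.

\begin{theorem}\label{thm:A}
Let $p$ be any prime and let $H\subset\PSL_2(\hat\Z)$ be open. Then $\phi_H^{-1}(\cT_\can)\simeq\cT_{\can,H}$ as metric graphs. This graph is a strong deformation retract of $X_H^{\an}$, and it retracts onto the pruned skeleton.
\end{theorem}

This is the one-dimensional case of a general statement. Let $F$ be a non-archimedean local field with integers $\OO$, uniformizer $\pi$ and residue field $\F_q$ of characteristic $p$. Let $h\geq2$. The segment $e_j$ is replaced by the simplex of Newton slopes
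\[
\Delta=\Big\{\lambda_1\geq\dots\geq\lambda_h\geq0:\ \sum_j(q^j-q^{j-1})\lambda_j=1\Big\}.
\]
For $\lambda\in\Delta$ we define
\begin{gather}
\varphi(s)=s+\sum_j(q^j-q^{j-1})\min(s,\lambda_j),\qquad m_{ij}(\lambda)=\inf\{m\geq0:\varphi^m(\lambda_i)\geq\lambda_j\},\label{eq:phi}\\
D_\lambda=\{g\in\SL_h(\OO):v(g_{ij})\geq m_{ij}(\lambda)\text{ for all }i,j\}.\notag
\end{gather}
Here $\varphi^m$ is the $m$-th iterate and $\inf\emptyset=\infty$.

Let $\cX$ be a geometric component of the smooth model of a Harris--Taylor Shimura variety of dimension $h-1$, with maximal level at the distinguished place and neat level away from $p$. More generally, $\cX$ may be any scheme satisfying (H1)--(H3) of Section~\ref{sec:setting}. Let $\cS$ be its finite set of supersingular points. Let $\Sigma_\can$ consist of $|\cS|$ copies of $\Delta$, glued along the facet $\lambda_h=0$ and labeled by the groups $D_\lambda$. An open subgroup $H\subset\SL_h(\OO)$ gives a covering $X_H$ of the geometric generic fiber $X$ of $\cX$, viewed as a Berkovich space.

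\begin{theorem}\label{thm:B}
There is a canonical embedding $\Sigma_\can\subset X$ with the following properties, for every open $H\subset\SL_h(\OO)$.
\begin{enumerate}
\item The inverse image of $\Sigma_\can$ in $X_H$ is the polyhedral complex $\Sigma_{\can,H}$ defined by the labeling, and it is a strong deformation retract of $X_H$.
\item $X_H$ is homotopy equivalent to the join $\cS*(H\bs\Tits)$, where $\Tits$ is the Tits building of $F^h$.
\end{enumerate}
In particular, $X_H$ is simply connected if $h\geq3$, and it is homotopy equivalent to a wedge of $(h-1)$-spheres if $H$ is a principal congruence subgroup.
\end{theorem}

\begin{theorem}\label{thm:C}
For every $F$ and $h$, the geometric connected components of the Lubin--Tate spaces of height $h$ and arbitrary level are contractible Berkovich spaces. If $F$ has characteristic zero, the same holds for the Drinfeld coverings of the $(h-1)$-dimensional Drinfeld space.
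\end{theorem}

The proof has two parts. We first retract $X$ onto $\Sigma_\can$ by growing polydiscs whose radii are read off from the Newton polygon of $[\pi]$. The monodromy of the tower on these polydiscs is a pro-$p$ group, and this forces the retraction to lift to every level. We then compute the decomposition groups over $\Sigma_\can$. At a generic point of one chamber, a ramification computation detects the $h$ simple affine roots, and these suffice to produce the whole Iwahori subgroup. Isogenies and limits give the remaining points.

\subsection{Connections to the literature}
Monodromy labelings, and Theorem~\ref{thm:A} for $p\geq5$, are due to Helminck \cite{Hel}. His graph for $X_0(p^r)$ is applied to Arakelov invariants in \cite{BCD}, again for $p\geq5$. The relation between Newton polygons, valuations of torsion points, isogenies and the Bruhat--Tits building was worked out by Yu \cite{Yu} and Fargues \cite{Far}. Section~\ref{sec:torsion} and the isogeny step of Proposition~\ref{prop:stab} follow their ideas. What we add to their picture is the exact geometric stabilizers and the deformation retraction at every level.

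At Iwahori level, the homotopy type in Theorem~\ref{thm:B} can be obtained from the semistable model of \cite{TY} and Berkovich's theorem \cite{Ber}. At deeper level the $\ell$-adic cohomology is known by \cite{Boy}. This governs the rational cohomology of the underlying space, but not its homotopy type.

Our retraction of $X$ is modeled on \cite{Ber}. Lemma~\ref{lem:pgroup} is a polydisc version of Raynaud's theorem on $p$-group coverings \cite{Ray}, and we prove it with Dwork's transfer argument. Measuring ramification by a splitting radius, as in Lemma~\ref{lem:radius}, is the point of view of \cite{AS}.

\subsection{Short outline of the paper}
Section~\ref{sec:prelim} contains three general lemmas. In Section~\ref{sec:tower} we construct the retraction and find the decomposition groups. In Section~\ref{sec:explicit} we deduce the three theorems, followed by formulas for toric ranks and component groups.

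\subsection{Notation}
\begin{itemize}
\item $\breve F$ is the completed maximal unramified extension of $F$, with integers $\breve\OO$ and residue field $k$. The completed algebraic closure of $F$ is $C$, and $v(\pi)=1$.
\item $K$ denotes a complete algebraically closed extension of $C$ with $|K^\times|=\mathbb R_{>0}$.
\item $\mathcal H(z)$ is the completed residue field of a Berkovich point $z$.
\item $\partial_\alpha$ denotes a Hasse derivative, so that $f(u+T)=\sum_\alpha\partial_\alpha f(u)T^\alpha$. These operators extend uniquely along \'etale maps.
\item $I\subset\GL_h(\OO)$ is the group of matrices that are upper triangular modulo $\pi$, and $I^+$ is its pro-$p$ Sylow subgroup. We put $G=\SL_h(\OO)$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Monodromy labelings}\label{sec:labelings}
We extend the definition in \cite{Hel} from trees to polyhedra. A \emph{monodromy labeling} of a compact polyhedron $\Sigma$ is a family of closed subgroups $D_x$, $x\in\Sigma$, of a profinite group $\Gamma$, with the following property. For each open normal subgroup $N$ there is a triangulation of $\Sigma$ such that $D_xN$ is constant on open simplices and can only grow on passing to a face. For an open subgroup $H\subset\Gamma$ we put
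\[
\Sigma_H=H\bs(\Gamma\times\Sigma)/\!\sim,\qquad (g,x)\sim(g',x)\iff gD_x=g'D_x.
\]
This is a finite cell complex with fiber $H\bs\Gamma/D_x$ over $x$. If $\Sigma$ is a metric tree and an edge $e$ has label $D$, the edge $HgD$ above it has length $\ell(e)/[D:D\cap g^{-1}Hg]$.

\subsection{Coverings of polydiscs}

\begin{lemma}\label{lem:pgroup}
Let $Y$ be a connected finite \'etale Galois covering of a closed polydisc over $K$, whose group is a $p$-group. Then exactly one point of $Y$ lies over the Gauss point $\zeta$.
\end{lemma}

\begin{proof}
We may assume that all radii are $1$. A proper decomposition group would lie in a normal subgroup of index $p$. It therefore suffices to rule out a connected Galois covering $\mathcal M(A')$ of degree $p$ with $p$ points $\zeta_1,\dots,\zeta_p$ over $\zeta$.

For such a covering, $\mathcal H(\zeta_i)=\mathcal H(\zeta)$. The operators $\partial_\alpha$ have norm at most $1$ on $\mathcal H(\zeta)$, and the supremum norm of $A'$ is $\max_i|f(\zeta_i)|$. Hence $\|\partial_\alpha f\|\leq\|f\|$ on $A'$. For $y\in\mathcal M(A')$, the formula
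\[
|f(\sigma(y))|=\sup_\alpha|\partial_\alpha f(y)|
\]
thus defines a point $\sigma(y)$: it is the Gauss norm of a Taylor series with bounded coefficients. This point lies over $\zeta$.

By weak approximation and clearing denominators, there are $f_i\in A'$ with $|f_i(\zeta_i)|=1$ and $|f_i(\zeta_j)|<1/2$ for $j\neq i$. Then $\sigma^{-1}(\zeta_i)=\bigcup_\alpha\{|\partial_\alpha f_i|>1/2\}$ is open, and it contains $\zeta_i$. These $p$ sets partition $\mathcal M(A')$, a contradiction.
\end{proof}

\subsection{Lifting homotopies}

\begin{lemma}\label{lem:lift}
Let a finite group act on a Hausdorff space $Y$, with quotient $f:Y\to X$. Let $\Phi:X\times[0,1]\to X$ be a homotopy starting at the identity. Suppose that each $y\in Y$ is the starting point of a lift $\gamma_y$ of the path $\Phi(f(y),\cdot)$, and that the stabilizer of $\gamma_y(t)$ increases with $t$. Then $\Psi(y,t)=\gamma_y(t)$ is continuous.
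\end{lemma}

\begin{proof}
Fix $y$. Suppose that $\Psi$ is discontinuous at $(y,t)$ for some $t$, and let $t_0$ be the infimum of such $t$. Let $D$ be the stabilizer of $\gamma_y(t_0)$. Choose a $D$-stable open neighborhood $W$ of $\gamma_y(t_0)$ with $gW\cap W=\emptyset$ for $g\notin D$. Choose a neighborhood $U$ of $f(y)$ and an interval $J\ni t_0$, open in $[0,1]$, with $\Phi(U\times J)\subset f(W)$ and $\gamma_y(J)\subset W$.

Take $s\in J$ with $s<t_0$, or $s=0$ if $t_0=0$. Then $\Psi(\cdot,s)$ is continuous at $y$. For $y'$ near $y$ we get $\gamma_{y'}(s)\in W$, and hence $\gamma_{y'}(J)\subset W$ by connectedness. For $t\in J$ with $t\geq t_0$, the group $D$ fixes $\gamma_y(t)$. This point therefore has a basis of $D$-stable neighborhoods $W'\subset W$, and these satisfy $W\cap f^{-1}f(W')=W'$. So the continuity of $\Phi$ implies that of $\Psi$ at $(y,t)$. This contradicts the choice of $t_0$.
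\end{proof}

\subsection{The Iwahori subgroup}
The simple affine roots give a homomorphism
\[
\kappa=(\kappa_1,\dots,\kappa_h):I^+\to\F_q^h,\qquad g\mapsto(g_{12},\dots,g_{h-1,h},g_{h1}/\pi)\bmod\pi.
\]

\begin{lemma}\label{lem:iwahori}
Let $N\subset\Gamma\subset I^+$ be closed subgroups, with $N$ normal in $\Gamma$ and $N\subset G$. If $\kappa(N)=\F_q^h$ and $\det\Gamma=1+\pi\OO$, then $N=I^+\cap G$.
\end{lemma}

\begin{proof}
Let $R$ be the closure of $[I^+,I^+\cap G]$. We claim that $R=\ker\kappa\cap G$. The inclusion $\subset$ is clear. By the Iwahori factorization, it remains to treat the elementary matrices $E_{ab}(x)$ in $\ker\kappa$ and the diagonal matrices in $I^+\cap G$.

Commutators with diagonal elements of $I^+$ give $E_{ab}(\pi x)$ for $a<b$ and $E_{ab}(\pi^2x)$ for $a>b$, where $x\in\OO$. The identity $[E_{ab}(x),E_{bc}(y)]=E_{ac}(xy)$ gives $E_{ac}(x)$ for $c\geq a+2$. Taking $b=h$ or $b=1$, it also gives $E_{ac}(\pi x)$ for $a>c$ and $(a,c)\neq(h,1)$. For $y\in\pi\OO$ we have, in $\SL_2$,
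\[
E_{21}(y)E_{12}(1)=E_{12}\big(\tfrac1{1+y}\big)\,\mathrm{diag}\big(\tfrac1{1+y},1+y\big)\,E_{21}\big(\tfrac y{1+y}\big).
\]
Modulo $R$, the diagonal factor therefore equals $E_{12}(\frac y{1+y})E_{21}(\frac{y^2}{1+y})$, which lies in $R$. Applying this to each simple root proves the claim.

It follows that $I^+/R\simeq\F_q^h\times(1+\pi\OO)$, and $\Gamma$ surjects onto this group. Since $R$ lies in the Frattini subgroup, $\Gamma=I^+$. So $N$ is normal in $I^+$, and $Q=(I^+\cap G)/N$ equals the closure of $[I^+/N,Q]$. In a pro-$p$ group this forces $Q=1$.
\end{proof}

\section{The geometric tower}\label{sec:tower}

\subsection{The setting}\label{sec:setting}
We treat two cases together.

In the \emph{global case}, $\cX$ is a smooth separated $\breve\OO$-scheme of finite type, with a $\pi$-divisible $\OO$-module $\cG$ of dimension $1$ and height $h$. We write $X$ for the Berkovich generic fiber over $C$ of its $\pi$-adic completion. Let $Z_g\subset\cX_k$ be the closed locus where the connected part of $\cG$ has height at least $g$. We assume:
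\begin{itemize}
\item[(H1)] At each closed point of $\cX_k$, the module $\cG$ over the completed local ring is the universal deformation of its fiber.
\item[(H2)] $Z_1,\dots,Z_{h-1}$ are irreducible and $\cS=Z_h$ is nonempty.
\item[(H3)] The determinant of the Tate module of $\cG$ is a constant local system on $X$.
\end{itemize}

In the \emph{local case}, $\cX=\mathrm{Spf}\,\breve\OO[[u_1,\dots,u_{h-1}]]$ is Lubin--Tate space, $\cG$ is the universal formal module, and $X$ is the open unit polydisc over $C$. We use Strauch's theorem \cite{Str}: over $\breve F$, the determinant of the Tate module is given by the Lubin--Tate character, a surjection $\mathrm{Gal}(\breve F^{\mathrm{sep}}/\breve F)\to\OO^\times$. In particular (H3) holds.

Fix a trivialization of the determinant. Bases of $\cG[\pi^m]$ of determinant $1$ form an $\SL_h(\OO/\pi^m)$-torsor $X_m\to X$. Let $X_\infty=\varprojlim X_m$, as a topological space, and let $X_H=H\bs X_\infty$. The stabilizer in $G$ of a point over $z\in X$ is the image of the absolute Galois group of $\mathcal H(z)$.

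Locally on $\cX$, choose a coordinate $x$ on the formal completion of $\cG$ along the zero section and write $[\pi](x)=\sum c_lx^l$. The ideals
\[
J_i=(c_l:l<q^{i+1})=(\pi,c_q,\dots,c_{q^i})
\]
do not depend on $x$. The ideal $J_i$ cuts out $Z_{i+1}$, and $J_h=(1)$. At a closed point of connected height $g$, the elements $\pi,c_q,\dots,c_{q^{g-1}}$ are part of a regular system of parameters, by (H1) and \cite{Dri}. So $\cX_k$ has dimension $h-1$ and $Z_g$ is smooth of dimension $h-g$.

Consequently the completion of $\cX$ is covered by finitely many \emph{charts}. These are affine opens $\mathrm{Spf}\,A$ with \'etale coordinates $u_1,\dots,u_{h-1}$ and an integer $g$ such that $u_i=c_{q^i}$ for $i<g$ and $J_g=A$. In the local case there is one chart, with $g=h$.

For $z\in X$, let $n_i(z)$ be the height at $q^i$ of the Newton polygon of $[\pi]_z$. This polygon is the lower convex hull of the points $(q^i,v(J_i(z)))$, so it varies continuously with $z$. We have $n_0=1$ and $n_h=0$. The slopes $\lambda_i=(n_{i-1}-n_i)/(q^i-q^{i-1})$ define a continuous map $\lambda:X\to\Delta$, and the function in \eqref{eq:phi} is
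\[
\varphi(s)=\min_i(n_i+q^is).
\]
We put $\rho_i=|\pi|^{n_i}$, so that $\rho_0\leq\dots\leq\rho_h=1$ and $|f(z)|\leq\rho_i(z)$ for $f\in J_i$.

\subsection{Valuations of torsion points}\label{sec:torsion}
For a torsion point $P$ of $\cG_z$, let $w(P)=v(x(P))$ if $P$ lies in the connected part, and $w(P)=0$ otherwise. A point $y\in X_\infty$ thus gives a function $w_y:F^h/\OO^h\to[0,\infty]$. Each value is continuous in $y$, since it is the valuation of the augmentation ideal of some $\cG[\pi^m]$ at a section.

For $\lambda\in\Delta$, let $\psi$ be the inverse of the homeomorphism $\varphi$ of $[0,\infty)$, and put
\[
w_\lambda\Big(\sum a_ie_i\Big)=\min_{i:\,v(a_i)<0}\psi^{-v(a_i)-1}(\lambda_i).
\]
For $s>0$, the set $\{w_\lambda\geq s\}$ is the image of the lattice
\[
\Lambda_s=\bigoplus_i\pi^{-k_i(s)}\OO e_i,\qquad k_i(s)=\#\{l\geq0:\psi^l(\lambda_i)\geq s\}.
\]
We have $k_j(s)\leq k_i(s)+m$ for all $s$ exactly when $\varphi^m(\lambda_i)\geq\lambda_j$. Hence $D_\lambda$ is the stabilizer of $w_\lambda$ in $G$. The conditions $\varphi^m(\lambda_i)\geq\lambda_j$ are closed and piecewise linear in $\lambda$, so the $D_\lambda$ form a monodromy labeling of $\Delta$.

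Let $\cB$ be the space of $\GL_h(\OO)$-translates of the functions $w_\lambda$, with the topology of pointwise convergence. Diagonal matrices fix $w_\lambda$, and any translate of $w_\lambda$ determines $\lambda$. By compactness, $\cB=(G\times\Delta)/\!\sim$ for the labeling $D_\lambda$. We write $\cB^\circ$ for the part where $\lambda_h>0$ and $\partial\cB$ for its complement. One may think of $\cB^\circ$ as the Bruhat--Tits building, compare \cite{Far}, but we will not use this.

\begin{lemma}\label{lem:adapted}
If $y\in X_\infty$ lies over $z$, then $w_y$ is a translate of $w_{\lambda(z)}$.
\end{lemma}

\begin{proof}
Choose a basis $P_{i,0}$ of $\cG_z[\pi]$ adapted to the filtration by $w$, so that $w(P_{i,0})=\lambda_i$. For $s>0$, the series $[\pi]$ maps the disc $v(x)\geq s$ onto the disc $v(x)\geq\varphi(s)$. We can therefore choose $P_{i,l}$ with $\pi P_{i,l}=P_{i,l-1}$ and $w(P_{i,l})=\psi^l(\lambda_i)$. These points give a basis of the Tate module.

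We show by induction on the order of $P$ that, if $w(P)\geq s$, then $P$ is a combination of those $P_{i,l}$ with $w(P_{i,l})\geq s$. Indeed, $\pi P$ is a combination of points $P_{i,l}$ with $w(P_{i,l})\geq\varphi(s)$. Subtracting the same combination of the $P_{i,l+1}$ from $P$ leaves a $\pi$-torsion point with $w\geq s$, for which the claim holds.
\end{proof}

For $\tau\in[0,1]$, let $\lambda(\tau)\in\Delta$ be the rescaling of $(\max(\lambda_i,\tau))_i$.

\begin{lemma}\label{lem:contract}
We have $D_\lambda\subset D_{\lambda(\tau)}$. The spaces $\cB$ and $\cB^\circ$ are $\GL_h(\OO)$-equivariantly contractible.
\end{lemma}

\begin{proof}
Formula \eqref{eq:phi} is homogeneous in $(s,\lambda)$, so we may ignore the rescaling. Replacing each $\lambda_i$ by $\max(\lambda_i,\tau)$ increases $\varphi$. If $\lambda_j>\tau$, then $\lambda_j$ is unchanged and $m_{ij}$ cannot increase. If $\lambda_j\leq\tau$, then $m_{ij}$ becomes $0$. Hence $gw_\lambda\mapsto gw_{\lambda(\tau)}$ is a well-defined equivariant homotopy. It ends at the single point with all slopes equal.
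\end{proof}

\subsection{The canonical retraction}
For a point $z$ of a chart and $r\in[0,1]^{h-1}$, define a point $z_r$ of the same chart by
\begin{equation}\label{eq:zr}
|f(z_r)|=\sup_\alpha|\partial_\alpha f(z)|\,r^\alpha .
\end{equation}
In the local case we only allow $r_i<1$, and $f$ runs through polynomials.

The map $(z,r)\mapsto z_r$ is continuous. To see this, it suffices by density to take $f\in A'=A\otimes\OO_{F'}$, with $F'/\breve F$ finite. The ring $A'[T]$ is Noetherian, so finitely many of the elements $(\partial_\alpha f)T^\alpha$ generate the ideal spanned by all of them. The supremum in \eqref{eq:zr} is then a maximum over a finite set of $\alpha$ that does not depend on $(z,r)$.

We define
\[
\Phi(z,t)=z_{t\rho(z)},\qquad \rho=(\rho_1,\dots,\rho_{h-1}).
\]
Lift $z$ to a $K$-point. Its residue class in $X_K$ is an open unit polydisc with coordinates $T_i=u_i-u_i(z)$. For $t<1$, the point $\Phi(z,t)$ is the image of the Gauss point of
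\[
P(z,t)=\{|T_i|\leq t\rho_i(z)\text{ for all }i\}.
\]
For $z'\in P(z,t)$ we have
\begin{equation}\label{eq:estimate}
|f(z')-f(z)|\leq t\rho_i(z)\qquad(f\in J_i,\ 0\leq i\leq h).
\end{equation}
Indeed, every element of $A$ varies by at most $t$ on $P(z,t)$. This settles the case $i\geq g$, where $\rho_i=1$. For $i<g$, write $f=a_0\pi+\sum_{j\leq i}a_ju_j$ and use $|u_j(z)|\leq\rho_j\leq\rho_i$.

Since $u_i\in J_i$, the inequalities \eqref{eq:estimate} also characterize $P(z,t)$ inside the residue class. So $\Phi$ does not depend on the chart for $t<1$, and by continuity for $t=1$. It is a homotopy on $X$ that commutes with all automorphisms of $(\cX,\cG)$.

Let $\|\cdot\|_r$ be the Gauss norm of radius $r\leq1$ in the variable $x$. We have $\|[\pi]_z\|_r=\max_i\rho_ir^{q^i}$. Applying \eqref{eq:estimate} to the coefficients $c_l$ gives
\begin{equation}\label{eq:pi}
\|[\pi]_{z'}-[\pi]_z\|_r\leq t\,\|[\pi]_z\|_r\qquad(z'\in P(z,t)).
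\end{equation}
In particular $\lambda$ is constant on $P(z,t)$, and $\Phi$ preserves $\lambda$.

For $s\in\cS$, take a chart around $s$ and let $\tilde s$ be the lift of $s$ with $u=0$. Put $\eta(s,\lambda)=\tilde s_\rho$, where $\rho$ is attached to $\lambda$. This point has $v(u_i)=n_i$, so its slopes are $\lambda$. In the local case we write $\eta_\lambda$, and $\Sigma_\can$ means $\Delta^\circ=\{\lambda_h>0\}$.

\begin{proposition}\label{prop:base}
The map $\eta$ embeds $\Sigma_\can$ in $X$, and $\Phi$ is a strong deformation retraction onto it.
\end{proposition}

\begin{proof}
The local case is clear, since $|u_i(z)|\leq\rho_i(z)$. In the global case, suppose that $|u_i(z)|\leq r_i$ for all $i$, and that $r_i<1$ exactly for $i<g'$. Then $z_r$ lies over the monomial point $\zeta_r$ of the unit polydisc. We have $|f(z_r)|<1$ if and only if all Hasse derivatives of $f$ in $u_{g'},\dots,u_{h-1}$ vanish at the reduction of $z$. So $z_r$ reduces to the generic point of the component of $V(\pi,u_1,\dots,u_{g'-1})$ through the reduction of $z$.

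These two properties determine $z_r$. Indeed, the chart is \'etale over affine space, and the residue field of $\mathcal H(\zeta_r)$ is purely transcendental over $k(u_{g'},\dots,u_{h-1})$.

It follows that $\Phi(z,1)$ depends only on $\lambda(z)$ and on the component of $Z_{g'}$ containing the reduction of $z$, where $g'$ is the connected height at $z$. It also follows that $\Phi(\cdot,1)$ fixes each $\eta(s,\lambda)$. By (H2), we get $\Phi(z,1)=\eta(s,\lambda(z))$. Here $s$ is the reduction of $z$ if $\lambda_h>0$, and $s$ is arbitrary otherwise. Thus $\eta$ induces a continuous bijection, hence a homeomorphism, from $\Sigma_\can$ to $\Phi(X,1)$. Since \eqref{eq:zr} is increasing in $r$, a point fixed at time $1$ is fixed at all times.
\end{proof}

\subsection{Lifting the retraction to the tower}

\begin{lemma}\label{lem:unipotent}
For $t<1$, the monodromy group of $X_m$ over $P(z,t)$ is a $p$-group.
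\end{lemma}

\begin{proof}
It suffices to show that the monodromy on $\cG[\pi]$ is unipotent. The ring $\OO_K[[T]]$ is local and strictly henselian. Over it, $\cG[\pi]$ is an extension of a constant group by the connected group $[\pi](x)=0$.

Let $z'\in P(z,t)$, and let $x$ be a root of $[\pi]_{z'}$ with $r=|x|\in(0,1)$. Let $Q$ run through the roots of $[\pi]_z$ in the open unit disc. By Weierstrass preparation and \eqref{eq:pi},
\[
\prod_Q|x-Q|=|[\pi]_z(x)|\leq t\,\|[\pi]_z\|_r<\prod_Q\max(r,|Q|).
\]
So $|x-Q|<|Q|$ for some $Q\neq0$. Any two of the open discs $|x-Q|<|Q|$ are equal or disjoint. On a connected component of the covering of nonzero roots, the function $x$ therefore stays in one of them. Hence the monodromy satisfies $w(\sigma Q-Q)>w(Q)$ for $Q\neq0$ in the connected part. It acts trivially on all graded pieces of the filtration by $w$.
\end{proof}

\begin{proposition}\label{prop:lift}
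The homotopy $\Phi$ lifts to a strong deformation retraction of $X_\infty$ onto the inverse image $\Sigma_\infty$ of $\Sigma_\can$. The lift commutes with $G$, and with all automorphisms of $(\cX,\cG)$ that preserve the trivialized determinant.
\end{proposition}

\begin{proof}
Lift $y\in X_m$ to a $K$-point, with image $z$. For $0<t<1$, consider the connected component over $P(z,t)$ that contains $y$. By Lemmas~\ref{lem:unipotent} and~\ref{lem:pgroup}, it has a unique point over the Gauss point. Let $\gamma_y(t)\in X_m$ be the image of this point. The construction commutes with extensions of $K$. So it depends only on $y$, it is equivariant, and it is compatible with changing $m$.

Paths lift along quotients by finite groups \cite[Theorem II.6.2]{Bre}. Lift the path defined by $z_{t\rho}$ in $X_K$ to a path starting at $y$. Up to time $t<1$ the lift stays in the component above, so it projects to $\gamma_y$. Hence $\gamma_y$ is continuous and extends continuously to $[0,1]$.

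Let $s\leq t<1$ and $y'=\gamma_y(s)$. After enlarging $K$, we can lift $y'$ to a $K$-point of the same component over $P(z,t)$. Its image $z'$ has $P(z',t)=P(z,t)$. So $\gamma_{y'}(t)=\gamma_y(t)$, and by equivariance the stabilizer of $\gamma_y(s)$ fixes $\gamma_y(t)$. By continuity this also holds for $t=1$.

Lemma~\ref{lem:lift} now shows that $(y,t)\mapsto\gamma_y(t)$ is continuous. Points over $\Sigma_\can$ do not move, as the fibers of $X_m\to X$ are finite. Finally, pass to the limit over $m$.
\end{proof}

\subsection{The tower over a generic point}
We now work in the local case. Call $\lambda$ \emph{generic} if $\lambda_1,\dots,\lambda_h$ are linearly independent over $\Q$. Equivalently, $1,n_1,\dots,n_{h-1}$ are independent. A point with generic slopes has $v(u_i)=n_i$, since each $(q^i,n_i)$ is a vertex of its polygon. By independence, such a point is the monomial point $\eta_\lambda$.

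Call $\lambda$ \emph{reduced} if $\lambda_1<q^h\lambda_h$. Since $\varphi(\lambda_h)=q^h\lambda_h$, the group $D_\lambda$ is then the inverse image of the parabolic subgroup of $\SL_h(\F_q)$ that preserves the slope filtration.

For generic $\lambda$, put $L=\mathcal H(\eta_\lambda)(\xi_1,\dots,\xi_{h-1})$ with $\xi_i^{q-1}=u_i$. This is the field of convergent Laurent series in the $\xi_i$ over $C$. Its residue field is $k$, and $v(L^\times)=\Q\oplus\bigoplus\Z v(\xi_i)$.

Embed $L$ in $K$. For $0<t<1$, let $B_t$ be the polydisc $|S_1|,\dots,|S_{h-1}|\leq t$ over $K$. Substituting $\xi_i(1+S_i)$ for $\xi_i$ gives a homomorphism $\iota:L\to\OO(B_t)$. Write $f\in L^\times$ as $c\,\xi^e(1+\epsilon)$, with $c\in C$ and $|\epsilon|<1$. Then
\begin{equation}\label{eq:iota}
\iota(f)/f=1+\sum_je_jS_j+(\text{terms of norm}<t).
\end{equation}

\begin{lemma}\label{lem:radius}
Let $L(W)/L$ be Galois of degree $q$, with $v(W^q)\notin p\,v(L^\times)$. Suppose that $|\sigma W-W|=\theta|W|$ for all $\sigma\neq1$, where $\theta<1$. Then the pullback of this covering to $B_t$ is trivial if $t<\theta^q$, and connected if $t>\theta^q$.
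\end{lemma}

\begin{proof}
Let $f=\sum a_lx^l$ be the minimal polynomial of $W$. Then $|a_0|=|W|^q$, and $v(W)$ has order $q$ modulo $v(L^\times)$. Hence $|a_lW^l|<|W|^q$ for $0<l<q$. A root $W'$ of $\iota(f)$, at any point of $B_t$, has $|W'|=|W|$. By \eqref{eq:iota},
\[
\prod_\sigma(W'-\sigma W)=(f-\iota(f))(W')=-a_0\sum_je_jS_j+(\text{terms of norm}<t|W|^q).
\]
Here $e$ is the exponent of $a_0$, so some $e_j$ is prime to $p$.

If $t<\theta^q$, then $W'$ lies in one of the $q$ disjoint open discs of radius $\theta|W|$ around the points $\sigma W$. Each disc contains a root at $S=0$. So the covering has $q$ components.

If $t>\theta^q$, we work at the Gauss point. There the product has norm $t|W|^q>\theta^q|W|^q$. This forces $|W'-W|>\theta|W|$, so the product has the same leading term as $(W'-W)^q$. After rescaling by constants in $K$, the residue of $W'-W$ is a $q$-th root of a nonzero linear form in the residues of the $S_j$. It has degree $q$ over the residue field of the Gauss point. So the covering is connected.
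\end{proof}

\begin{proposition}\label{prop:generic}
Let $\lambda$ be generic and reduced, and let $y\in X_\infty$ satisfy $w_y=w_\lambda$. Then the stabilizer $N$ of $y$ in $G$ is $I\cap G$.
\end{proposition}

\begin{proof}
The point $y$ lies over $\eta_\lambda$, and $N\subset D_\lambda=I\cap G$. Let $P_i$ be the torsion point $\pi^{-1}e_i$ for $i\leq h$, and let $P_{h+1}=\pi^{-2}e_1$. Put $\lambda_{h+1}=q^{-h}\lambda_1$. Then $w(P_i)=\lambda_i$ and $\lambda_1>\dots>\lambda_{h+1}$. With $\xi_0=\pi^{1/(q-1)}$ and $\xi_h=1$, we have
\begin{equation}\label{eq:xi}
q^{i-1}\lambda_i=v(\xi_{i-1}/\xi_i)\qquad(1\leq i\leq h).
\end{equation}

\emph{The torus.} Modulo $\pi$, the $i$-th diagonal entry of a Galois element $\sigma$ is the residue of $\sigma(a)/a$, for $a=x(P_i)^{q^{i-1}}$. This residue depends only on $v(a)$, since the residue field is algebraically closed. By \eqref{eq:xi}, it is the Kummer character of $\xi_{i-1}/\xi_i$. So $N$ surjects onto the diagonal torus of $\SL_h(\F_q)$, and $N\cap I^+$ is the image of the absolute Galois group of $L$.

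\emph{The simple affine roots.} For $1\leq i\leq h$, let $V_i$ be the span of $P_1,\dots,P_{i-1}$. For $a\in\F_q$, put
\[
W_{i,a}=\prod_{Q\in V_i}x(P_{i+1}+aP_i+Q).
\]
Over $L$ we have $\sigma W_{i,a}=W_{i,a+\kappa_i(\sigma)}$. The series $\prod_{Q\in V_i}(x+_{\cG}x(Q))$ is a homomorphism of formal groups \cite{Lub}. Hence
\[
v(W_{i,a})=q^{i-1}\lambda_{i+1},\qquad v(W_{i,a}-W_{i,a'})=q^{i-1}\lambda_i\quad(a\neq a').
\]
By \eqref{eq:xi}, the valuation of $W_{i,0}^q$ is $v(\xi_i/\xi_{i+1})$ if $i<h$, and $v(\xi_0/\xi_1)$ if $i=h$. In both cases it lies in $v(L^\times)$ but not in $p\,v(L^\times)$. So $W_{i,0}$ has degree $q$, and it generates the extension cut out by $\kappa_i$.

Lemma~\ref{lem:radius} now applies. It shows that $\kappa_i$ is trivial on the fundamental group of $B_t$ for $t<t_i$, and surjective for $t>t_i$, where
\[
t_i=|\pi|^{q^i(\lambda_i-\lambda_{i+1})}.
\]
The $t_i$ are pairwise distinct, because $\lambda$ is generic. Take $t$ slightly larger than $t_i$. We obtain a subgroup of $N\cap I^+$ on which $\kappa_i$ is surjective, and on which $\kappa_j$ vanishes whenever $t_j>t_i$. Letting $i$ vary gives $\kappa(N\cap I^+)=\F_q^h$.

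\emph{Conclusion.} Let $\Gamma\subset I$ be the Galois image at the image of $\eta_\lambda$ in Lubin--Tate space over $\breve F$. The monomial point $\eta_\lambda$ is fixed by $\mathrm{Gal}(\breve F^{\mathrm{sep}}/\breve F)$. So the absolute Galois group of its image surjects onto this group, with kernel the absolute Galois group of $\mathcal H(\eta_\lambda)$. Thus $N$ is normal in $\Gamma$, and $\det\Gamma=\OO^\times$ by Strauch's theorem. Lemma~\ref{lem:iwahori}, applied to $N\cap I^+\subset\Gamma\cap I^+$, gives $N\supset I^+\cap G$. Together with the torus, this proves the proposition.
\end{proof}

\subsection{The tower over the canonical polyhedron}

\begin{proposition}\label{prop:stab}
In both the local and the global case, the stabilizer in $G$ of a point $y\in\Sigma_\infty$ equals the stabilizer of $w_y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:adapted} we may assume $w_y=w_\lambda$. We must show that $D_\lambda$ fixes $y$. If $\lambda_h>0$, then $y$ lies over a supersingular residue class, and (H1) puts us in the local case. There $\Sigma_\infty\to\Delta^\circ$ is open, being a quotient by $G$. So $y$ is a limit of points $y_\nu$ with generic slopes.

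\emph{Step 1: $\lambda$ is reduced.} The slopes of $y_\nu$ are eventually reduced. By Proposition~\ref{prop:generic}, each such $y_\nu$ is fixed by one of the finitely many Iwahori subgroups of $G$. Hence so is $y$. Its stabilizer is therefore the inverse image of a parabolic subgroup of $\SL_h(\F_q)$ that preserves the slope filtration. It remains to see that this subgroup acts irreducibly on each graded piece.

Let $\lambda_{a+1}=\dots=\lambda_b$ be a maximal block of equal slopes, with $b-a\geq2$. Extending scalars from $C$ to $K$ can only shrink the stabilizer. Over $K$, we rescale $x$ by a constant of valuation $\lambda_b$ and reduce $[\pi]$. The nonzero elements of the graded piece then correspond to the distinct roots of
\[
\bar u_a+\bar u_{a+1}x^{q^{a+1}-q^a}+\dots+\bar u_bx^{q^b-q^a}.
\]
Here $\bar u_1,\dots,\bar u_{h-1}$ are the residues of the rescaled coordinates, and $\bar u_0,\bar u_h$ are nonzero constants. The residue field of $\eta_\lambda$ is the rational function field in $\bar u_1,\dots,\bar u_{h-1}$. The polynomial is irreducible over it, since it is linear in $\bar u_{a+1}$ with coprime coefficients. So the Galois group is transitive on the nonzero elements of the graded piece.

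\emph{Step 2: $\lambda_h>0$.} Choose $s\in(0,\lambda_h)$ that is not of the form $\psi^l(\lambda_i)$. Since $\varphi(\sigma)=q^h\sigma$ for $\sigma\leq\lambda_h$, we have $\Lambda_{s/q^h}=\pi^{-1}\Lambda_s$. Let $q^c=[\Lambda_s:\OO^h]$. Dividing $\cG_y$ by $\Lambda_s/\OO^h$ multiplies $w$ by $q^c$ outside the kernel. The slopes of the quotient are therefore the numbers
\begin{equation}\label{eq:slopes}
q^c\psi^{k_i(s)}(\lambda_i)\in[q^{c-h}s,q^cs),\qquad 1\leq i\leq h,
\end{equation}
in some order. They are reduced. If $\lambda$ is generic, they are also generic. Indeed, the formula $\varphi(\sigma)=\min_l(n_l+q^l\sigma)$ shows by induction on $m$ that
\[
\psi^m(\lambda_i)\in\Q^\times\lambda_i+\sum_{j>i}\Q\lambda_j.
\]

The group $\GL_h(F)$ acts by homeomorphisms on the full Lubin--Tate tower. Its action replaces the Tate module by other lattices, that is, it acts through isogenies \cite{Dri,RZ}. The full tower is a union of copies of $X_\infty$. Let $y'$ and $y'_\nu$ be the translates of $y$ and $y_\nu$ that replace $\OO^h$ by a fixed basis of $\Lambda_s$.

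By the choice of $s$ and the continuity of $w$, the lattice $\{w_{y_\nu}\geq s\}$ eventually equals $\Lambda_s$. So $y'_\nu$ has generic slopes, and hence lies over $\Sigma_\can$. Therefore the limit $y'$ lies over $\Sigma_\can$ too, and its slopes \eqref{eq:slopes} are reduced.

Every element of $D_\lambda$ preserves all the lattices $\Lambda_\sigma$. It thus preserves the Tate module of $y'$ and the slope filtration on its $\pi$-torsion. By Step 1, its conjugate under the change of basis fixes $y'$. Translating back, it fixes $y$.

\emph{Step 3: $\lambda_h=0$.} We are in the global case. Fix $s\in\cS$. For $\tau>0$, choose $y_\tau$ over $\eta(s,\lambda(\tau))$ with $w_{y_\tau}=w_{\lambda(\tau)}$. By Step 2 and Lemma~\ref{lem:contract}, $D_\lambda$ fixes $y_\tau$. As $X_\infty$ is compact, these points have an accumulation point $y_0$ for $\tau\to0$. It lies over $\eta(s,\lambda)$, it has $w_{y_0}=w_\lambda$, and it is fixed by $D_\lambda$. Now $y=gy_0$ for some $g\in G$, and $g$ fixes $w_\lambda$. So $g\in D_\lambda$ and $y=y_0$.
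\end{proof}

\begin{corollary}\label{cor:model}
The projection and the function $w_y$ define a $G$-equivariant homeomorphism
\[
\Sigma_\infty\xrightarrow{\ \sim\ }\Sigma_\can\times_\Delta\cB.
\]
The target is $\cB^\circ$ in the local case. In the global case it consists of $|\cS|$ copies of $\cB$ glued along $\partial\cB$. Automorphisms of $(\cX,\cG)$ preserving the trivialized determinant act on it only through their action on $\cS$.
\end{corollary}

\begin{proof}
The map is continuous. It is surjective by Lemma~\ref{lem:adapted} and injective by Proposition~\ref{prop:stab}. Both sides are Hausdorff and proper over $\Sigma_\can$, so it is a homeomorphism. The automorphisms in question preserve $w_y$.
\end{proof}

\section{Explicit skeleta and homotopy types}\label{sec:explicit}

\subsection{Shimura varieties}
We first check (H1)--(H3) for a component $\cX$ of a Harris--Taylor variety. It is smooth and projective, and (H1) holds, by \cite[Section III.4]{HT}.

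The strata $Z_g\smallsetminus Z_{g+1}$ are affine by \cite{Ito}. The complement of a nonempty affine open in a projective variety is nonempty in dimension at least $1$, and connected in dimension at least $2$ \cite[Section II.6]{Har}. Since $Z_1=\cX_k$ is irreducible and each $Z_g$ is smooth, (H2) follows by induction.

The geometric monodromy is the closure of an arithmetic subgroup of the unitary group. The reduced norms of its elements are units of a CM field that have absolute value $1$ at every infinite place. They are therefore roots of unity, and they are trivial at neat level. This gives (H3).

Every compact open subgroup of $\GL_h(F)$ is conjugate into $\GL_h(\OO)$. So the spaces $X_H$ account for the geometric components at all levels at the distinguished place.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (1) follows from Proposition~\ref{prop:lift} and Corollary~\ref{cor:model} after dividing by $H$. The complex $\Sigma_{\can,H}$ consists of $|\cS|$ copies of $H\bs\cB$, glued along the subcomplex $H\bs\partial\cB$. By Lemma~\ref{lem:contract} each copy is contractible. Hence $X_H\simeq\cS*(H\bs\partial\cB)$.

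The Tits building is obtained from the facet $\lambda_h=0$ by using the labels
\[
\{g\in G:g_{ij}=0\text{ whenever }\lambda_i<\lambda_j\}.
\]
These groups lie in $D_\lambda$, which gives a map $H\bs\Tits\to H\bs\partial\cB$. We show by induction on $h$ that this is a homotopy equivalence, for $H$ open in either $\SL_h(\OO)$ or $\GL_h(\OO)$. For $h=1$ both sides are empty.

Filter both sides by the number $g<h$ of nonzero slopes. The $g$-th step attaches one piece for each $H$-orbit of direct summands $W\subset\OO^h$ of rank $g$. Let $H_W\subset\GL(W)$ be the image of the stabilizer of $W$; it is open. In $H\bs\Tits$, the piece is the cone on $H_W\bs\Tits(W)$, attached along its base. In $H\bs\partial\cB$, it is $H_W\bs\cB(W)$, attached along $H_W\bs\partial\cB(W)$. Both pieces are contractible, and the map between the attaching subcomplexes is an equivalence by induction. The gluing lemma for CW pairs completes the induction and proves (2).

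For $h\geq3$ the building is connected, so the join is simply connected. If $H$ is the principal congruence subgroup of level $\pi^m$, then $H\bs\Tits$ is the complex of flags of free summands of $(\OO/\pi^m)^h$. This is homotopy equivalent to a wedge of $(h-2)$-spheres \cite{Sca}.
\end{proof}

\subsection{The Lubin--Tate and Drinfeld towers}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A Lubin--Tate space of finite level is geometrically a disjoint union of spaces $X_H$ of the local case. By Proposition~\ref{prop:lift} and Corollary~\ref{cor:model}, $X_H$ deformation retracts onto $H\bs\cB^\circ$. This is contractible by Lemma~\ref{lem:contract}.

Let $D$ be the central division algebra of invariant $1/h$ over $F$, and let $D^1$ be its group of elements of reduced norm $1$. The group $\OO_D^\times$ acts on $(\cX,\cG)$, and it acts on the trivializations of the determinant through the reduced norm \cite{Str}. By the theorem of Faltings and Fargues \cite{FGL}, the Berkovich spaces of the two towers at infinite level are equivariantly homeomorphic. The Drinfeld covering attached to an open subgroup $U\subset\OO_D^\times$ is therefore, topologically, a disjoint union of copies of $(U\cap D^1)\bs X_\infty$.

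Our retraction commutes with $D^1$, and this group acts trivially on $\Sigma_\infty=\cB^\circ$ by Corollary~\ref{cor:model}. So each copy deformation retracts onto $\cB^\circ$.
\end{proof}

\subsection{Modular curves}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $N=p^nM$, with $M\geq3$ prime to $p$, such that $X(N)$ covers $X_H$. Take $F=\Q_p$ and $h=2$. Let $\cX$ be the component of $Y(M)$ over $W(k)$ with the chosen Weil pairing, and let $\cG=E[p^\infty]$. Hypotheses (H1)--(H3) hold by the Serre--Tate theorem, the smoothness and connectedness of $\cX_k$, the existence of supersingular curves, and the Weil pairing; see \cite{KM}.

\emph{The retraction.} The complement of $X$ in $X(M)^{\an}$ is the union of the residue discs of the cusps. By the Tate curve, their inverse image in $X(N)^{\an}$ is a finite disjoint union of open discs, each with the $N$-th root of the Tate parameter as a coordinate. We retract these discs radially to their boundary points, which lie in $X_n$. We then apply Proposition~\ref{prop:lift}. Both steps commute with $\SL_2(\Z/N\Z)$. So $X_H^{\an}$ strongly deformation retracts onto the inverse image of the image of $\Sigma_\can$ in $X(1)^{\an}$.

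\emph{The tree.} Parametrize $\Delta$ by $r=n_1\in[0,p/(p+1)]$. For $r>0$, the point $\eta(s,r)$ is the Gauss point of the disc $v(u_1)\geq r$ in the residue class of $s$. So $r$ is arc length. The stabilizer of this point in $\PSL_2(\Z/M\Z)$ is that of $s$, which has order $b_j$. A finite map of curves expands an edge by its local degree \cite{ABBR}. Hence the image of this segment in $X(1)^{\an}$ has length $b_jp/(p+1)$, and it starts at the Gauss point. The disc $v(u_1)\geq p/(p+1)$ contains every $W(k)$-point reducing to $s$. So the image is $e_j$.

\emph{The labels.} We have $\lambda_1=(1-r)/(p-1)$ and $\lambda_2=r/(p^2-p)$. On $[\lambda_2,\lambda_1]$, the map $\varphi(\sigma)=p\sigma+r$ multiplies $\sigma+r/(p-1)$ by $p$. It follows that
\[
\varphi^m(\lambda_2)\geq\lambda_1\iff p^{m-1}(p+1)r\geq1.
\]
Thus $D_\lambda$ is the first factor in \eqref{eq:table}.

By Corollary~\ref{cor:model}, the inverse image of $\cT_\can$ in $X(N)^{\an}$ consists of copies of a quotient of $\cB$, indexed by $\cS$ and glued along the boundary. The group $\SL_2(\Z/p^n\Z)$ acts through $\cB$, and $\SL_2(\Z/M\Z)$ acts through $\cS$. For each $j$, take the point $s_j\in\cS$ defined by the chosen basis. Its stabilizer is the image of $A_j$. The points $(s_j,w_\lambda)$ form a continuous section over $\cT_\can$, and their stabilizers are the images of the groups \eqref{eq:table}. Dividing by $H$ gives $\phi_H^{-1}(\cT_\can)\simeq\cT_{\can,H}$. The lengths agree because the local degrees are the indices of Section~\ref{sec:labelings}.

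Finally, choose a skeleton of $X_H^{\an}$ that contains this graph and, in positive genus, the minimal skeleton. All these graphs are connected and have the same first Betti number. They therefore differ only by trees attached at single points, and they have the same pruning.
\end{proof}

\subsection{Toric ranks and component groups}
For a subgroup $D\subset\SL_2(\hat\Z)$, let $c(D)$ be the number of orbits of $D$ on $\PSL_2(\hat\Z)/H$.

\begin{corollary}
For every prime $p$ and every open $H$, the semistable toric rank of the Jacobian of $X_H$ is
\[
1-c\big(B\times\SL_2(\hat\Z')\big)+\sum_j\Big(c(B\times A_j)-c\big(\SL_2(\Z_p)\times A_j\big)\Big).
\]
\end{corollary}

\begin{proof}
The labels increase with $r>0$. For small $\epsilon>0$, each component over $\{r\geq\epsilon\}$ is thus a tree with exactly one point over the endpoint of $e_j$. Contract these trees. The remaining edges are counted by the $c(B\times A_j)$, and the vertices by the other terms.
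\end{proof}

Now let $H$ be the image of $H_p\times H'$, where $H_p\subset\SL_2(\Z_p)$ and $H'\subset\SL_2(\hat\Z')$ both contain $-1$. This includes $X_0(N)$ for every $N$. Let $\cS'$ be the set of supersingular points of level $H'$, and put $\omega_s=|\mathrm{Aut}(s)|/2$. Give the tree $H_p\bs\cB$ the metric induced by the parameter $r$ and the labels $D_\lambda$, and let $\mathcal L=H_p\bs\partial\cB$.

Write $\Z[\,\cdot\,]^0$ for formal sums of degree zero. Let $Q_1$ be the form $\sum\omega_sa_s^2$ on $\Z[\cS']^0$. Let $Q_2$ be the length pairing on $\Z[\mathcal L]^0=H_1(H_p\bs\cB,\mathcal L)$.

\begin{corollary}\label{cor:comp}
For every $p$, the monodromy pairing of $X_H$ is $Q_1\otimes Q_2$ on $\Z[\cS']^0\otimes\Z[\mathcal L]^0$. Over a field of absolute ramification index $e$ over which $X_H$ is semistable, the geometric component group is the cokernel of $e\,Q_1\otimes Q_2$.
\end{corollary}

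\begin{proof}
By Theorem~\ref{thm:A}, the graph consists of copies of $H_p\bs\cB$, indexed by $s\in\cS'$ and glued along $\mathcal L$. The index that divides the edge lengths is a product of a $p$-part and a prime-to-$p$ part, and the latter is $b_j/\omega_s$. So the copy for $s$ is scaled by $\omega_s$. A cycle is a family of relative cycles in these trees whose boundaries add up to zero. This gives the lattice and the pairing. The last claim is Grothendieck's description of the component group \cite{SGA}.
\end{proof}

\begin{example}
For $H_p=I_1$, the tree is a segment of length $1$. At $p=2$, the group $A_j/\pm1$ has two orbits on $\mathbb P^1(\F_7)$, each with $\omega_s=3$. So the skeleton of $X_0(14)$ is a circle of length $6$. At $p=3$ there are two orbits on $\mathbb P^1(\F_5)$, each with $\omega_s=2$. So $X_0(15)$ gives a circle of length $4$. This agrees with the minimal discriminants $-2^67^3$ and $3^45^4$.
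\end{example}

\begin{remark}
If all $\omega_s$ equal $1$, then $\det Q_1=|\cS'|$. The closed formulas for $X_0(N)$ in \cite[Section 4.4]{Hel} use a diagonalization of this factor with determinant $2(3/2)^{|\cS'|-2}$. For $|\cS'|\geq4$ they should be replaced by Corollary~\ref{cor:comp}.
\end{remark}

\subsection{Future directions}
Our retraction contracts the trees that are removed by pruning. We therefore do not determine their lengths, the residue curves on them, or a field of semistable reduction. In higher dimension, it would be interesting to treat $p$-divisible groups of dimension greater than one. The three lemmas of Section~\ref{sec:prelim} do not depend on the formal group, but our choice of polydiscs does.

\end{document}
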